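\documentclass[reqno,11pt]{amsart}
\usepackage{amsthm,amsfonts,amssymb}
\usepackage{hyperref}

\newtheorem*{THM}{Theorem}
\newtheorem{Thm}{Theorem}[section]
\newtheorem{Lem}[Thm]{Lemma}
\newtheorem{Cor}[Thm]{Corollary}
\newtheorem{Prop}[Thm]{Proposition}
\theoremstyle{remark}
\newtheorem{example}[Thm]{Example}
\theoremstyle{definition}
\newtheorem{Def}[Thm]{Definition}
\numberwithin{equation}{section}

\newcommand{\A}{\mathbb{A}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\tg}{\widetilde{\mathfrak{g}}}
\newcommand{\tI}{\widetilde{I}}
\newcommand{\tA}{\widetilde{A}}
\newcommand{\tB}{\widetilde{B}}
\newcommand{\fM}{\mathfrak{M}}
\newcommand{\fL}{\mathfrak{L}}
\newcommand{\fU}{\mathfrak{U}}
\newcommand{\cb}{\mathcal{B}}
\newcommand{\ce}{\mathcal{E}}
\newcommand{\ch}{\mathcal{H}}
\newcommand{\ck}{\mathcal{K}}
\newcommand{\cn}{\mathcal{N}}
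\newcommand{\co}{\mathcal{O}}
\newcommand{\bK}{\mathbf{K}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\im}{im}
\DeclareMathOperator{\coker}{coker}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\IC}{IC}

\title[Extended Quiver Varieties]{Extended Quiver Varieties and Non-Simply Laced Lie Algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\parskip=4pt \baselineskip=14pt

\begin{abstract}
We show that the Lie algebras of types $B$, $C$, $F_4$ and $G_2$ govern the cohomology of a rank one local system on Nakajima's quiver varieties of types $D$, $E_7$ and $E_6$. The local system comes from a cyclic cover modeled on the extended Springer resolution. We prove that the Lagrangian components on which it is trivial form the crystal of an irreducible representation of the non-simply laced algebra, and that its direct image decomposes according to weight multiplicities. On graded quiver varieties, its Betti numbers and intersection cohomology are the $(q,t)$-characters and Kazhdan--Lusztig polynomials which Hernandez defined algebraically in 2004. In type $A$, we recover the theorem of Graham, Precup and Russell that each Lusztig sheaf resembles the Springer sheaf of a smaller group.
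\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}\label{sec.intro}

Nakajima's quiver varieties form a family of symplectic resolutions which includes the Springer resolution of type $A$. The components of their central fibers index bases of the irreducible representations of a simple Lie algebra \cite{Nak98}. The Betti numbers and intersection cohomology of their graded versions give the $(q,t)$-characters and Kazhdan--Lusztig polynomials of the quantum loop algebra \cite{Nak01,Nak04}. Since the construction begins with a graph, it applies to simply laced Lie algebras. Hernandez \cite{Her04} defined $(q,t)$-characters and Kazhdan--Lusztig polynomials for the remaining types by an algebraic recursion, which raised the problem of finding varieties whose cohomology they measure.

This paper constructs such varieties. Our starting point is the extended Springer resolution, a branched cover of the Springer resolution introduced by Graham \cite{Gra22}. Graham, Precup and Russell showed that for $SL_n(\C)$ it produces the Lusztig sheaves of the generalized Springer correspondence \cite{GPR23a}. They then proved that the Lusztig sheaf of a central character of order $d$ has the stalks of the Springer sheaf of $SL_{n/d}(\C)$, up to shifts \cite{GPR23b}. We observe that the unramified part of their cover makes sense on quiver varieties of types $A$, $D$ and $E$. It again yields the Springer theory of a smaller Lie algebra, and in types $D$ and $E$ the smaller algebra is not simply laced.

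Here is the setting; details appear in Sections~\ref{sec.notation} and~\ref{sec.covers}. Each row of the following table gives a simply laced Lie algebra $\tg$, a path in its Dynkin diagram (in Bourbaki's numbering), an integer $d$, and a Lie algebra $\fg$.
\begin{equation}\label{e.table}
\begin{array}{c|c|c|c}
\tg & \text{path} & d & \fg\\ \hline
A_{Nd-1} & 1,2,\ldots,Nd-1 & d\geq 1 & A_{N-1}\\
D_{2n} & 1,2,\ldots,2n-1 & 2 & B_n\\
D_{n+2} & n+1,\ n,\ n+2 & 2 & C_n\\
E_7 & 2,4,5,6,7 & 2 & F_4\\
E_6 & 1,3,4,5,6 & 3 & G_2
\end{array}
\end{equation}
Color a vertex black if it lies on the path in a position not divisible by $d$, and white otherwise. The fundamental weights at the white vertices span the weight lattice of $\fg$. For a weight $\mu$ of $\fg$, the quiver variety $\fM(\mu,W)$ of $\tg$ has a determinantal divisor for each black vertex. The complement $\fM^\circ(\mu,W)$ of these divisors has a natural cyclic cover of degree $d$, and hence a rank one local system $\ck$. We write $\A_\mu$ for the normalized direct image of $\ck$ on the affine quiver variety, whose strata $\co_\lambda$ are indexed by dominant weights.

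\begin{THM}[See Theorems~\ref{thm.crystal} and~\ref{thm.springer} below]
If the framing $W$ is given by a dominant weight $\lambda$ of $\fg$, then the components of the central fibers on which $\ck$ is generically trivial form the crystal of the irreducible $\fg$-module $V(\lambda)$. For an arbitrary framing,
\[
\A_\mu\cong\bigoplus_\lambda \IC(\co_\lambda,\ck)\otimes V(\lambda)_\mu,
\]
where $\lambda$ runs over the dominant weights of $\fg$ for which $\co_\lambda$ is nonempty.
\end{THM}

The same construction applies to graded quiver varieties, where it gives the geometric meaning of Hernandez's polynomials.

\begin{THM}[See Theorems~\ref{thm.standard} and~\ref{thm.KL} below]
On the graded quiver varieties of $\tg$, the Betti numbers of the central fibers with coefficients in $\ck$ are the coefficients of the standard $(q,t)$-characters of $\fg$. The multiplicities in the direct images of $\ck$ are the coefficients of the simple $(q,t)$-characters of $\fg$. The Poincar\'e polynomials of the stalks of the sheaves $\IC(\co_m,\ck)$ are Hernandez's Kazhdan--Lusztig polynomials for $\fg$.
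\end{THM}

Among the consequences are a formula for the Betti numbers in the ungraded case (Corollary~\ref{cor.betti}), which in type $A$ is the formula of \cite{GPR23b}; the hard Lefschetz property for the coefficients of all simple $(q,t)$-characters (Corollary~\ref{cor.lefschetz}); and a bound on the tensor product multiplicities of $\fg$ by those of $\tg$ (Corollary~\ref{cor.tensor}).

There are several earlier geometric approaches to the non-simply laced types. Folding by a diagram automorphism gives canonical bases and crystals \cite{Lus93,Sav05}. It relates $F_4$ to $E_6$ and $G_2$ to $D_4$, so it is a different mechanism from ours. Other approaches use modules over truncated polynomial rings \cite{GLS18}, quivers with potential \cite{HL16,VV23}, or Coulomb branches \cite{NW23}. The work closest to our second theorem is that of Fujita, Hernandez, Oh and Oya \cite{FHOO22,FHOO23}. They proved positivity for Hernandez's polynomials and simple $(q,t)$-characters using algebraic isomorphisms with simply laced quantum Grothendieck rings. As far as we know, the descriptions by stalks and Betti numbers given here are new. The pairs in \eqref{e.table} are familiar at the level of Weyl groups: that of $\fg$ is the relative Weyl group of a cuspidal datum for $\tg$ \cite{Lus84}. Our proofs follow the axiomatic method of \cite{Nak04,VV03}. We identify crystals, sheaves and polynomials; we do not construct an action of $\fg$ by correspondences.

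The paper is organized as follows. Section~\ref{sec.notation} recalls quiver varieties and $(q,t)$-characters. Section~\ref{sec.covers} defines $\ck$ and proves the vanishing statements which remove the black vertices from the theory. We compute Poincar\'e polynomials in Section~\ref{sec.poincare} and decompose the direct images in Section~\ref{sec.sheaves}.


\section{Background and notation}\label{sec.notation}

All varieties, sheaves and cohomology groups are over $\C$. Fix a row of \eqref{e.table}. Let $\tI=I\sqcup J$ be the set of vertices of $\tg$, with $I$ white and $J$ black, and write $k\sim l$ for adjacency. From now on, the vertices of the path are named $1,\ldots,Nd-1$ in order. Note that in every row, all neighbors of a black vertex lie on the path.

\subsection{The smaller Lie algebra}

We treat the graded case $\Gamma=\Z$ and the ungraded case $\Gamma=\{0\}$ together. A \textit{monomial} is a Laurent monomial $m=\prod Y_{k,p}^{u_{k,p}(m)}$ in variables indexed by $\tI\times\Gamma$. It is \textit{dominant} if all exponents are nonnegative, and \textit{white} if $u_{k,p}(m)=0$ for all $k\in J$. Set
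\[
\tA_{k,p}=Y_{k,p-1}Y_{k,p+1}\prod_{l\sim k}Y_{l,p}^{-1},\qquad \tA^{\,v}=\prod_{k,p}\tA_{k,p}^{\,v_{k,p}}.
\]
In the ungraded case we identify monomials with weights, so that $Y_k=e^{\omega_k}$ and $\tA_k=e^{\alpha_k}$.

For $i\in I$, let $r_i=d$ if $i$ is on the path, and $r_i=1$ otherwise. The connected component $K_i$ of $i$ in $J\cup\{i\}$ has type $A_{2r_i-1}$, with middle vertex $i$. Define
\begin{equation}\label{e.A}
A_{i,p}=\prod_{a,b=1}^{r_i}\tA_{i+a-b,\;p+a+b-r_i-1},
\end{equation}
which is $\tA_{i,p}$ if $r_i=1$. The product telescopes. The result is $Y_{i,p-r_i}Y_{i,p+r_i}$, times $Y_{j,p}^{-1}$ for each white $j$ attached to an end of $K_i$, times, when $r_i>1$, the factor $\prod_{a=1}^{r_i}Y_{j,p+2a-r_i-1}^{-1}$ for each white $j\sim i$. Thus the $A_{i,p}$ are the Frenkel--Reshetikhin monomials \cite{FR99} of the Lie algebra $\fg$ in \eqref{e.table}, whose long simple roots correspond to the white vertices on the path. (In the first row, $q$ is replaced by $q^d$.) In the ungraded case, the white weights form the weight lattice of $\fg$, and $A_i=e^{\beta_i}$, where the $\beta_i$ are its simple roots.

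\begin{Lem}\label{lem.white}
Let $\Gamma=\Z$. If $\tA^{\,v}$ is white, then it is a product of the $A_{i,p}^{\pm1}$.
\end{Lem}

\begin{proof}
Write $v_k=\sum_p v_{k,p}z^p$ and $[a]=(z^a-z^{-a})/(z-z^{-1})$, and put $v_0=v_{Nd}=0$. The hypothesis says that $v_{k-1}+v_{k+1}=[2]v_k$ for black $k$. Hence
\[
v_{i+d}=[d]v_{i+1}-[d-1]v_i\qquad (i=0,d,\ldots,(N-1)d).
\]
By induction, $[r_i]$ divides $v_i$ for every white $i$. The exponent vector in \eqref{e.A} has component $z^p[r_i]$ at $i$ and no other white component. After dividing by a product of the $A_{i,p}^{\pm1}$, we may therefore assume that $v_i=0$ for all white $i$. The displayed equation then gives $v_{i+1}=0$, and the recursion gives $v=0$.
\end{proof}

\subsection{Quiver varieties}\label{ss.quiver}

The facts in this subsection can be found in \cite{Lus98,Nak98,Nak01,VV03}. Choose signs with $\varepsilon(\bar h)=-\varepsilon(h)$ on the oriented edges. A \textit{datum} $x$ consists of finite dimensional $\tI\times\Gamma$-graded spaces $V,W$ and maps
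\[
B_h:V_{k,p}\to V_{l,p-1}\ \ (h:k\to l),\qquad a:W_{k,p}\to V_{k,p-1},\qquad b:V_{k,p}\to W_{k,p-1},
\]
such that each sequence
\[
C_{k,p}(x):\quad V_{k,p+1}\xrightarrow{\ \sigma=(b,\,B_h)\ }W_{k,p}\oplus\bigoplus_{h:k\to l}V_{l,p}\xrightarrow{\ \rho=(a,\,\varepsilon(h)B_{\bar h})\ }V_{k,p-1}
\]
is a complex. We place it in degrees $-1,0,1$. Let $v,w$ be the dimension vectors, and let $u_{k,p}$ be the Euler characteristic of $C_{k,p}(x)$. The monomial of $x$ is $m=\prod Y_{k,p}^{u_{k,p}}=e^W\tA^{-v}$, where $e^W=\prod Y_{k,p}^{w_{k,p}}$.

Data with $W=0$ are the $\Gamma$-graded modules over the preprojective algebra $\Pi$. This algebra is finite dimensional, and its simple modules are one-dimensional. A datum is \textit{stable} if $\ker b$ contains no nonzero $B$-stable subspace, or equivalently if all $H^{-1}(C_{k,p})$ vanish. It is generated by $W$ if and only if all $H^1(C_{k,p})$ vanish.

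The quiver variety $\fM(m,W)$ is the quotient of the set of stable data with monomial $m$ by the free action of $G_V=\prod GL(V_{k,p})$. It is nonempty for finitely many $m$, and is then smooth and connected. For stable $x,x'$, the first order deformations of $x\oplus x'$ by maps from $x$ to $x'$ form a space of dimension
\begin{equation}\label{e.pairing}
\begin{split}
\langle x,x'\rangle&=\sum_{k,p}\big(v_{k,p+1}u'_{k,p}+w_{k,p}v'_{k,p-1}\big)\\
&=\sum_{k,p}\big(v_{k,p+1}w'_{k,p}+u_{k,p}v'_{k,p-1}\big).
\end{split}
\end{equation}
The dimension of $\fM(m,W)$ is $D(m,W)=\langle x,x\rangle$.

There is a projective morphism $\pi:\fM(m,W)\to\fM_0(W)$ to an affine variety, which is contracted to a point $0$ by scaling $(B,a,b)$. The \textit{central fiber} $\fL(m,W)=\pi^{-1}(0)$ is defined by $a=0$, or equivalently by the vanishing of all compositions $bB_{h_1}\cdots B_{h_s}a$. In the ungraded case it has pure dimension $D(m,W)/2$. The map $\pi$ embeds the open set of data generated by $W$. Its image $\co_m$ is empty unless $m$ is dominant, and the $\co_m$ partition $\fM_0(W)$. In general $\pi(x)=\pi(x')$, where $x'\subseteq x$ is generated by $W$.

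\subsection{The $(q,t)$-characters}\label{ss.qt}

We recall the construction of \cite{Her04}, in the presentation of \cite{HL15} and \cite[\S3]{FHOO22}. (Some references interchange $t$ and $t^{-1}$.) Let $\Gamma=\Z$. The quantum torus of $\fg$ is the $\Z[t^{\pm1/2}]$-module with basis the white monomials and product $m*m'=t^{\cn(m,m')/2}mm'$. Here $\cn$ is a skew-symmetric bicharacter, of which we need only the property
\begin{equation}\label{e.N}
\tfrac12\,\cn(A_{i,p},m)=u_{i,p-r_i}(m)-u_{i,p+r_i}(m).
\end{equation}
The bar involution fixes the monomials and inverts $t^{1/2}$. Let $\bK_i$ be the subalgebra generated by the elements $Y_{i,p}+Y_{i,p}A_{i,p+r_i}^{-1}$ and the $Y_{j,p}^{\pm1}$ with $j\in I\setminus\{i\}$. The quantum Grothendieck ring is $\bK=\bigcap_{i\in I}\bK_i$.

An element of $\bK$ is determined by the coefficients of its dominant monomials. Let $F_t(Y_{i,p})$ be the element whose dominant part is $Y_{i,p}$. At $t=1$ it is the $q$-character of a fundamental module \cite{FM01}. For $m$ white and dominant, the \textit{standard $(q,t)$-character} $E_t(m)$ is the product of the $F_t(Y_{i,p})^{*u_{i,p}(m)}$ in order of decreasing $p$, normalized so that $m$ has coefficient $1$. The \textit{simple $(q,t)$-character} $L_t(m)$ is the unique bar-invariant element of $E_t(m)+\sum_{m'}t^{-1}\Z[t^{-1}]E_t(m')$. Both families are bases of $\bK$, and the \textit{Kazhdan--Lusztig polynomials} are defined by
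\[
E_t(m)=\sum_{m'}P_{m,m'}(t)\,L_t(m').
\]


\section{Determinants and cyclic covers}\label{sec.covers}

In this section we define the local system $\ck$. We then show that its cohomology vanishes in three situations: near the boundary, on the cells attracted to boundary points, and on the fibers over data whose monomial is not white.

\subsection{The extended quiver variety}

Let $m$ be white and let $W$ be arbitrary. Define $\fM^\circ(m,W)\subseteq\fM(m,W)$ to be the open set on which $C_{k,p}$ is acyclic for all black $k$ and all $p$. For a subvariety $X$, write $X^\circ=X\cap\fM^\circ(m,W)$.

Once bases are chosen, each of these acyclic complexes has a determinant $\tau_{k,p}\in\C^\times$. Put
\[
f=\prod_{k\in J}\prod_{p\in\Gamma}\tau_{k,p}^{\,k}.
\]
Set $c_k=k$ for black $k$, and $c_k=0$ for white $k$. The function $f$ is a semi-invariant of $G_V$, and the determinant of $V_{l,p}$ occurs in its weight with exponent $\pm(2c_l-\sum_{k\sim l}c_k)$. This integer is divisible by $d$ for every $l$. Therefore the weight is $\theta^d$ for a unique character $\theta$ of $G_V$.

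\begin{Def}
The \textit{extended quiver variety} is the quotient by $G_V$ of the cover $y^d=f$, where $G_V$ acts on $y$ through $\theta$. It is an \'etale cover of $\fM^\circ(m,W)$ with group $\mu_d$. Fix a faithful character of $\mu_d$, and let $\ck$ be the corresponding rank one local system on $\fM^\circ(m,W)$.
\end{Def}

Determinants of acyclic complexes are multiplicative in short exact sequences, up to a sign depending only on dimensions. Hence $\ck$ is multiplicative as well. If $e^W$ is white, then $f$ depends only on $B$.

\begin{example}\label{ex.springer}
Let $\tg=\mathfrak{sl}_n(\C)$, and let $W=\C^n$ be placed at an end vertex. The ungraded variety of weight zero is the Springer resolution, and the $\tau_k$ are the simple root coordinates. The extension of $\ck$ by zero is an isotypic component of the direct image of the constant sheaf of the extended Springer resolution; compare \cite{GPR23a}.
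\end{example}

For a subvariety $X\subseteq\fM(m,W)$, define the weight polynomial
\[
P(X)=\sum_{k,e}(-1)^{k+e}\dim\operatorname{Gr}_e H^k_c(X^\circ,\ck)\,t^e,
\]
using the weight filtration on the cohomology of the cover. It is additive over locally closed decompositions and multiplicative for external products.

We repeatedly use the following \textit{monodromy principle}. Suppose $\C^\times$ or $S^1$ acts on a space, and the pullback of $\ck$ by the action map is $\mathcal L\boxtimes\ck$ for a nontrivial rank one local system $\mathcal L$. Then the cohomology of $\ck$ vanishes, with or without compact supports. Indeed, a loop in the group acts on the cohomology both as the identity and as a scalar different from $1$.

\subsection{Local coordinates}

Let $m$ be any monomial and fix $x\in\fM(m,W)$. Each $\rho$ induces a map of vector bundles $\coker\sigma\to V_{k,p-1}$. In suitable frames near $x$, this map is the direct sum of an identity matrix and a matrix
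\[
s_{k,p}\in\Hom\big(H^0(C_{k,p}(x)),\,H^1(C_{k,p}(x))\big)
\]
of functions vanishing at $x$.

\begin{Prop}\label{prop.coordinates}
The entries of all the matrices $s_{k,p}$, taken together, have linearly independent differentials at $x$.
\end{Prop}

\begin{proof}
The differential of $s_{k,p}$ is the map $\ker\rho\to\coker\rho$ induced by the variation $\delta\rho$. Thus a linear relation is given by maps $\psi:V_{k,p-1}\to\ker\rho$ which vanish on $\im\rho$, such that $\sum\tr(\psi\,\delta\rho)=0$ for all variations satisfying $\delta(\rho\sigma)=0$. We must show that $\im\psi\subseteq\im\sigma$.

By linear algebra, there are maps $\xi:V_{k,p-1}\to V_{k,p+1}$ with
\[
\sum\tr(\psi\,\delta\rho)=\sum\tr\big(\xi\,(\delta\rho\,\sigma+\rho\,\delta\sigma)\big)
\]
for all $(\delta B,\delta a,\delta b)$. Write $\psi=(\psi_W,\psi_h)$. Comparing coefficients of $\delta a$ and $\delta B_{\bar h}$ gives
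\[
\psi_W=b\xi,\qquad \psi_h=B_h\xi-\xi B_h.
\]
The subspace $V^+=\im a+\im B$ is $B$-stable and killed by $\psi$. The two equations show that $\xi(V^+)$ is a $B$-stable subspace of $\ker b$, so it is zero. In particular $\xi B_h=0$, and hence $\psi=\sigma\xi$.
\end{proof}

For the rest of this subsection $m$ is white. Then $s_{k,p}$ is square for black $k$, and near $x$ the function $f$ is a unit times $\prod\det(s_{k,p})^{\pm k}$. Let $j:\fM^\circ(m,W)\to\fM(m,W)$ be the inclusion.

\begin{Cor}\label{cor.clean}
The map $j_!\ck\to Rj_*\ck$ is an isomorphism. Moreover, $H^k_c(\fL^\circ(m,W),\ck)$ is pure of weight $k$, so $P(\fL(m,W))$ is its Poincar\'e polynomial.
\end{Cor}

\begin{proof}
If $x\notin\fM^\circ$, then some $s_{k,p}$ with $k$ black has positive size. Choose a polydisc around $x$ whose coordinates include the entries of all the $s_{l,p'}$. Let $S^1$ rotate the first row of $s_{k,p}$. Since $d\nmid k$, the monodromy principle shows that the stalk of $Rj_*\ck$ at $x$ vanishes.

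Thus $j_!\ck$ is pure, and so is $R\pi_*j_!\ck$. The $d$-th power of the scaling action lifts to the cover and contracts $\fM_0(W)$ to $0$. Hence the stalk $H^k_c(\fL^\circ,\ck)$ at $0$ is isomorphic to $H^k(\fM^\circ,\ck)$. The first group has weights at most $k$, and the second has weights at least $k$.
\end{proof}

Now let $\C^\times$ act on $\fM(m,W)$, either by a power of the scaling action or through graded automorphisms of $W$. By \cite{BB73}, the points attracted to a connected component $F$ of the fixed locus form a bundle of affine spaces over $F$, say of rank $e$.

\begin{Prop}\label{prop.cells}
Let $X\subseteq F$ be a subvariety, and let $X^+$ be the set of points attracted to $X$. Then $P(X^+)=t^{2e}P(X)$.
\end{Prop}

\begin{proof}
The part of $X^+$ over $X^\circ$ is contained in the invariant open set $\fM^\circ$, and there $\ck$ is pulled back from $X^\circ$. This part contributes $t^{2e}P(X)$. It remains to show that $H^*_c(Z^\circ,\ck)=0$ when $Z$ is the cell attracted to a fixed point $x\notin\fM^\circ$.

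The frames defining the $s_{k,p}$ can be chosen homogeneous, on an invariant affine neighborhood of $x$. This neighborhood contains $Z$, and the entries of the $s_{k,p}$ are homogeneous functions. Those which are not contracted by the action vanish on $Z$. By Proposition~\ref{prop.coordinates}, the others have independent differentials on $T_xZ$. By the graded Nakayama lemma, they belong to a system of global coordinates on $Z$.

Since $Z$ is an affine space, $\ck|_{Z^\circ}$ is the Kummer local system of $\prod\det(s_{k,p})^{\pm k}$. Choose a black $k$ for which some $s_{k,p}$ has positive size. Either $Z^\circ$ is empty, or scaling the coordinates in the first row of this matrix defines an action to which the monodromy principle applies.
\end{proof}

\subsection{Fibrations}

Fix a subdiagram $K\subseteq\tI$, with preprojective algebra $\Pi_K$. For a stable datum $x$, let $x'\subseteq x$ be generated by $W$ and the $V_{l,p}$ with $l\notin K$. It is the unique subdatum such that $x/x'$ is a $\Pi_K$-module and $H^1(C_{k,p}(x'))=0$ for $k\in K$.

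Let $X\subseteq\fM(m,W)$ be the locally closed set on which $x'$ has a given monomial $m'$, and assume it is nonempty. Let $\fU\subseteq\fM(m',W)$ be the open set on which $H^1(C_{k,p})=0$ for $k\in K$. Choose $W'$ with dimensions $u_{k,p}(m')$ for $k\in K$. We write $\fL_K$ and $D_K$ for the central fiber and the dimension of the quiver variety of $K$ with framing $W'$ and dimension vector $v-v'$. Expanding \eqref{e.pairing} gives
\begin{equation}\label{e.additive}
D(m,W)=D(m',W)+D_K.
\end{equation}
The first part of the next result is a relative form of Lusztig's description of the central fiber \cite{Lus98}; see also \cite{KSc16}. We include a proof because the other parts use it.

\begin{Prop}\label{prop.fibration}
\begin{enumerate}
\item The map $X\to\fU$, $x\mapsto x'$, is a Zariski locally trivial bundle with fiber $\fL_K$ and connected structure group.
\item Suppose $J\subseteq K$, and $m,m'$ are both white. Then $\fU=\fU^\circ$, and locally on $\fU$ we have $X^\circ\cong\fU\times\fL_K^\circ$ and $\ck\cong\ck\boxtimes\ck$.
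\item Suppose $J\subseteq K$, and $m$ is white but $m'$ is not. Then each fiber of $X^\circ\to\fU$ has a $\C^\times$-action to which the monodromy principle applies.
\end{enumerate}
\end{Prop}

\begin{proof}
(1) Let $x'\in\fU$, and let $U$ be a $\Pi_K$-module. Writing the maps in block form, we see that extensions $0\to x'\to x\to U\to0$ are classified by the middle cohomology $\Ext^1(U,x')$ of a complex with terms
\[
\bigoplus_{k,p}\Hom\big(U_{k,p+1},\,C^\bullet_{k,p}(x')\big).
\]
This complex is an exact functor of $U$. For simple $U$ it is one of the $C_{k,p}(x')$ with $k\in K$, whose only cohomology is $H^0\cong W'_{k,p}$. By induction on length, it has only middle cohomology for every $U$. So $\Ext^1(-,x')$ is exact, and is represented by an injective $\Pi_K$-module $R(x')$ whose socle in degree $(k,p+1)$ is $W'_{k,p}$.

An extension is stable exactly when it splits over no simple submodule of $U$, that is, when its class $\iota:U\to R(x')$ is injective. Hence the fiber over $x'$ is the variety of submodules of $R(x')$ of dimension $v-v'$. Applied to the diagram $K$ and the datum $(0,W')$, this argument identifies the same variety with $\fL_K$.

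The homogeneous components of $R(x')$ are the values of $\Ext^1(-,x')$ on the indecomposable projectives, so they form vector bundles on $\fU$. We obtain a family of isomorphic modules, and $X$ is its relative Grassmannian of submodules. The structure group $\Aut R(x')$ is the unit group of a finite dimensional algebra. It is therefore connected, and its torsors are Zariski locally trivial.

(2) For black $k$, the complex $C_{k,p}(x')$ is acyclic. So $C_{k,p}(x)$ is acyclic if and only if $C_{k,p}(U)$ is, and in that case $f(x)=\pm f(x')f(U)$. The last factor defines $\ck$ on $\fL_K^\circ$, since $e^{W'}$ is white.

(3) For black $k$, the complex $C_{k,p}(x)$ is acyclic if and only if $C_{k,p}(U)$ has cohomology only in degree $-1$ and the connecting map $H^{-1}(C_{k,p}(U))\to W'_{k,p}$ is bijective. Up to sign, this map is the restriction of $\iota$ to the socle. By multiplicativity of determinants, $\tau_{k,p}(x)$ is the determinant of this map, to the power $\pm1$, times factors depending only on $x'$ and on $U$.

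Since $m'$ is not white, $R(x')$ has an indecomposable summand whose socle is at a black vertex $k$. Let $z\in\C^\times$ scale this summand and fix a complement. Replacing $\iota$ by $z\circ\iota$ commutes with changes of basis in $U$, preserves acyclicity, and multiplies $f$ by $z^{\pm k}$. As $d\nmid k$, this is the required action.
\end{proof}


\section{Poincar\'e polynomials}\label{sec.poincare}

Throughout this section, $e^W$ is white. In the graded case, define
\[
\ce(W)=\sum_{m\text{ white}}t^{-D(m,W)}P(\fL(m,W))\,m .
\]
Our goal is to prove that $\ce(W)=E_t(e^W)$.

\subsection{A product formula}

\begin{Prop}\label{prop.product}
Suppose $W=W^1\oplus W^2$, and every degree $p$ occurring in $W^1$ is at least every degree occurring in $W^2$. Then
\[
\ce(W)=t^{-\cn(e^{W^1},\,e^{W^2})/2}\ \ce(W^1)*\ce(W^2).
\]
\end{Prop}

\begin{proof}
Let $\C^\times$ scale $W^1$. The fixed components of $\fM(m,W)$ are the products $\fM(m^1,W^1)\times\fM(m^2,W^2)$ with $m^1m^2=m$. Choose the direction in which deformations from $x^2$ to $x^1$ are attracted, so that the cells have dimension $\langle x^2,x^1\rangle$.

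We claim that $\fL(m,W)$ is the set of points attracted to the subvarieties $\fL(m^1,W^1)\times\fL(m^2,W^2)$. One inclusion holds because $\fL(m,W)$ is projective and invariant. Conversely, consider a composition $bB\cdots Ba$ at an attracted point. Its block $W^1\to W^2$ vanishes because the limit exists, and its diagonal blocks vanish because they are invariant. Its block $W^2\to W^1$ vanishes because the composition lowers degrees. This proves the claim.

A fixed point $x^1\oplus x^2$ lies in $\fM^\circ$ if and only if $m^1,m^2$ are white and both summands lie in $\fM^\circ$. On this locus $\ck=\ck\boxtimes\ck$. By Proposition~\ref{prop.cells}, the coefficient of $m$ in $\ce(W)$ is the sum, over white $m^1,m^2$, of the product of the corresponding coefficients times $t$ to the power
\[
\langle x^2,x^1\rangle-\langle x^1,x^2\rangle
=\sum_{k,p}v^2_{k,p}(u^1_{k,p-1}-u^1_{k,p+1})-\sum_{k,p}v^1_{k,p}(w^2_{k,p-1}-w^2_{k,p+1}).
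\]
Only white $k$ contribute. By Lemma~\ref{lem.white}, $v^1$ and $v^2$ are integer combinations of the exponent vectors in \eqref{e.A}. For each such vector the sums telescope to the right side of \eqref{e.N}. So the exponent is
\[
\tfrac12\cn(\tA^{\,v^2},m^1)-\tfrac12\cn(\tA^{\,v^1},e^{W^2})=\tfrac12\cn(m^1,m^2)-\tfrac12\cn(e^{W^1},e^{W^2}),
\]
as required.
\end{proof}

Each diagram $K_i$ belongs to the first row of \eqref{e.table}, with $N=2$ and $d=r_i$. Together with the product formula, the next lemma computes $\ce$ for these diagrams.

\begin{Lem}\label{lem.rankone}
For the diagram $K_i$ and $e^W=Y_{i,p}$, we have $\ce(W)=Y_{i,p}+Y_{i,p}A_{i,p+r_i}^{-1}$, and both terms come from a single point.
\end{Lem}

\begin{proof}
The injective module $R_i$ at the middle vertex of $A_{2r_i-1}$ has a basis indexed by the boxes of an $r_i\times r_i$ square. The diagonal of a box determines its vertex. The graded submodules correspond to Young diagrams in the square, and each quiver variety is a point. The monomial of a diagram has a factor $Y$ for each addable box and a factor $Y^{-1}$ for each removable box. These boxes lie on distinct diagonals. A diagram which is neither empty nor full has at least two of them, so its monomial is not white. The empty and the full diagram have neither socle nor top at a black vertex, so they lie in $\fM^\circ$.
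\end{proof}

\subsection{Standard $(q,t)$-characters}

\begin{Thm}\label{thm.standard}
Let $\Gamma=\Z$ and let $e^W$ be white. Then $H^k_c(\fL^\circ(m,W),\ck)=0$ for odd $k$, and
\[
E_t(e^W)=\sum_{m\text{ white}}\ \sum_k\dim H^k_c(\fL^\circ(m,W),\ck)\ t^{k-D(m,W)}\,m.
\]
\end{Thm}

\begin{proof}
By Corollary~\ref{cor.clean}, the right side is $\ce(W)$. We first show that $\ce(W)\in\bK_i$ for each $i\in I$. Apply Proposition~\ref{prop.fibration} with $K=J\cup\{i\}$, and note that $x$ lies in a central fiber if and only if $x'$ does. The monomials $m'$ which are not white contribute nothing. If $m'$ is white, then $W'$ is supported at $i$, so $\fL_K$ is a central fiber for $K_i$. Using \eqref{e.additive}, we obtain
\begin{equation}\label{e.screening}
\ce(W)=\sum_{m'\text{ white}}t^{-D(m',W)}P\big(\fU\cap\fL(m',W)\big)\Big(\sum_{v''}t^{-D_K}P(\fL_K)\,m'\tA^{-v''}\Big),
\end{equation}
where $v''=v-v'$.

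Proposition~\ref{prop.product} and Lemma~\ref{lem.rankone} compute the inner sum. By \eqref{e.N}, the value of $\cn(A_{i,p},-)$ on a monomial depends only on its exponents at the vertex $i$. So the powers of $t$ are the same in the quantum tori for $K_i$ and for $\fg$. Up to a power of $t^{1/2}$, the inner sum is therefore a $*$-product of elements $Y_{i,p}+Y_{i,p}A^{-1}_{i,p+r_i}$ and a monomial in the other white variables. Hence it lies in $\bK_i$, and $\ce(W)\in\bK$.

The proof of Proposition~\ref{prop.product} also shows that each $P(\fL_K)$ is a polynomial in $t^2$. So if $\ce^{\mathrm{odd}}(W)$ is defined using only the odd parts of the $P(\fL(m,W))$, then \eqref{e.screening} gives $\ce^{\mathrm{odd}}(W)\in\bK$ as well.

Now let $e^W=Y_{i,p}$, and suppose that $m$ is dominant and $\fM(m,W)\neq\emptyset$. Each matrix $s_{k,p'}$ has at least as many columns as rows. By Proposition~\ref{prop.coordinates}, they are all surjective at some point, which is then generated by $W$. On the other hand $a=0$, since the compositions $bB\cdots Ba$ lower degrees and $W$ lies in one degree. So $V=0$ and $m=Y_{i,p}$. Comparing dominant monomials, we get $\ce(W)=F_t(Y_{i,p})$ and $\ce^{\mathrm{odd}}(W)=0$. The general case follows from Proposition~\ref{prop.product} and its proof.
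\end{proof}

\begin{example}
Let $\tg=A_3$, $d=2$, and $e^W=Y_{2,0}Y_{2,2}$. For $m=e^WA_{2,2}^{-1}$ we have $D(m,W)=2$. The central fiber is the projective line of choices of $V_{2,3}$, and $\fL^\circ$ is the complement of a point. Thus $m$ has coefficient $t+t^{-1}$ in Nakajima's character for $\mathfrak{sl}_4$, and coefficient $1$ in $\ce(W)$.
\end{example}

\subsection{The ungraded varieties}

Let $\lambda=\sum_{i\in I}\lambda_i\omega_i$ be a dominant weight of $\fg$. We write $\fL(\mu,\lambda)$ and $D(\mu,\lambda)$ for the ungraded objects with $e^W=e^\lambda$. Put $m_\lambda=\prod_i Y_{i,0}^{\lambda_i}$. For $m=m_\lambda\prod A_{i,p}^{-n_{i,p}}$, define
\[
\operatorname{wt}(m)=\sum_{i,p}u_{i,p}(m)\,\omega_i,\qquad
\kappa(m)=\sum_{i,p}n_{i,p}\sum_{s=p-r_i}^{p+r_i-1}u_{i,s}(m).
\]

\begin{Cor}\label{cor.betti}
The groups $H^k_c(\fL^\circ(\mu,\lambda),\ck)$ vanish for odd $k$. The sum
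\[
\sum_{\mu,k}\dim H^k_c(\fL^\circ(\mu,\lambda),\ck)\ t^{k-D(\mu,\lambda)}e^\mu
\]
is obtained from $E_t(m_\lambda)$ by replacing each $m$ with $t^{-\kappa(m)}e^{\operatorname{wt}(m)}$. At $t=1$, it is the character of a tensor product of fundamental modules of the quantum loop algebra of $\fg$.
\end{Cor}

\begin{proof}
The fixed components of the scaling action are the graded varieties with $W$ in degree $0$, and these equal their central fibers. The ungraded $\ck$ restricts to the graded $\ck$. Let $T_s$ be the part of the tangent space at a fixed point given by variations of degree $s-1$. The symplectic form pairs $T_s$ with $T_{2-s}$, and the ungraded central fiber is the union of the cells tangent to $\bigoplus_{s<0}T_s$. If this space has dimension $e$, then
\[
D(\mu,\lambda)=2e+2\dim T_0+\dim T_1.
\]
By stability, $V$ lies in positive degrees. So \eqref{e.pairing} gives
\[
\dim T_0+\dim T_1=\sum_{k,p}u_{k,p}(v_{k,p}+v_{k,p+1}),
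\]
which equals $\kappa(m)$ for white $m$ by \eqref{e.A}. Now apply Proposition~\ref{prop.cells}, Corollary~\ref{cor.clean} and Theorem~\ref{thm.standard}.
\end{proof}

\begin{example}
In the first row of \eqref{e.table}, only degrees $p\in d\Z$ occur in $E_t(m_\lambda)$, and the result of the substitution does not depend on $d$. In Example~\ref{ex.springer}, the orbit of Jordan type $\nu$ is the stratum of weight $\sum_j\omega_{\nu_j}$, where $\omega_n=0$. This weight is white exactly when $d$ divides all parts of $\nu$. By Proposition~\ref{prop.fibration}, the cohomology of the Springer fiber with coefficients in $j_!\ck$ vanishes for all other $\nu$. When $d$ divides $\nu$, it is the cohomology of the Springer fiber of type $\nu/d$, shifted so that the top degrees agree. This is the formula of \cite[\S5]{GPR23b}.
\end{example}


\section{Lusztig sheaves on quiver varieties}\label{sec.sheaves}

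Let $W$ be any framing. For white $m$, we define the \textit{Lusztig sheaf}
\[
\A_m=R\pi_*\,j_!\ck\,[D(m,W)]
\]
on $\fM_0(W)$. If $m'$ is white, then $\co_{m'}$ is an open subset of $\fM^\circ(m',W)$, so it carries the local system $\ck$.

\begin{Lem}\label{lem.summands}
Let $\co_{m'}$ be a nonempty stratum.
\begin{enumerate}
\item If $m'$ is not white, then $\A_m$ vanishes on $\co_{m'}$. If $m'=e^{W'}$ is white, then
\[
\ch^{k-D(m,W)}(\A_m)|_{\co_{m'}}\cong\ck\otimes H^k_c(\fL^\circ(m,W'),\ck).
\]
\item The complex $\A_m$ is a direct sum of shifts of the sheaves $\IC(\co_{m'},\ck)$ with $m'$ white. Each $\IC(\co_{m'},\ck)$ is a summand of $\A_{m'}$.
\end{enumerate}
\end{Lem}

\begin{proof}
Apply Proposition~\ref{prop.fibration} with $K=\tI$. Then $\fU=\co_{m'}$ and $X=\pi^{-1}(\co_{m'})$. This gives (1) on a dense Zariski open set. That suffices, since both sides are local systems on a smooth connected variety.

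By Corollary~\ref{cor.clean}, $j_!\ck[D(m,W)]$ is the intersection complex of a local system of finite order. So $\A_m$ is a direct sum of shifts of simple perverse sheaves \cite{BBD82}. By (1), the cohomology sheaves of each summand are sums of copies of $\ck$ on the white strata, and zero on the others. This forces the summand to have the stated form. The last assertion holds because $\pi$ maps $\fM(m',W)$ onto $\overline{\co}_{m'}$ and is an isomorphism over $\co_{m'}$.
\end{proof}

\subsection{Kazhdan--Lusztig polynomials}

\begin{Thm}\label{thm.KL}
Let $\Gamma=\Z$, and let $\co_{m'}$ and $\co_{m''}$ be nonempty strata with $m',m''$ white.
\begin{enumerate}
\item The multiplicity of $\IC(\co_{m'},\ck)[-k]$ in $\A_m$ is the coefficient of $t^km$ in $L_t(m')$.
\item For $x\in\co_{m''}$,
\[
\sum_k\dim\ch^k_x\big(\IC(\co_{m'},\ck)\big)\,t^{k+\dim\co_{m''}}=P_{m'',m'}(t).
\]
\end{enumerate}
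Every nonzero Kazhdan--Lusztig polynomial of $\fg$ occurs in \textup{(2)}, with $e^W=m''$ and $x=0$.
\end{Thm}

\begin{proof}
Let $\ell(m')$ be the generating function of the multiplicities in (1). It is bar-invariant by the relative hard Lefschetz theorem \cite{BBD82}. Let $Q_{m'',m'}$ be the left side of (2). The matrix $Q$ is unitriangular for the closure order, and its off-diagonal entries lie in $t^{-1}\Z[t^{-1}]$.

Take stalks at $x$ in the decomposition of Lemma~\ref{lem.summands}(2), and sum over $m$. Lemma~\ref{lem.summands}(1), equation~\eqref{e.additive} and Theorem~\ref{thm.standard} give
\begin{equation}\label{e.expansion}
E_t(m'')=\sum_{m'}Q_{m'',m'}\,\ell(m').
\end{equation}
Inverting $Q$, we see that $\ell(m')$ lies in $E_t(m')+\sum_{m}t^{-1}\Z[t^{-1}]E_t(m)$. Hence $\ell(m')=L_t(m')$. So \eqref{e.expansion} is the expansion which defines the $P_{m'',m'}$, and the remaining assertions follow.
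\end{proof}

The relative hard Lefschetz theorem now strengthens the positivity theorem of \cite{FHOO23}.

\begin{Cor}\label{cor.lefschetz}
In types $B$, $C$, $F_4$ and $G_2$, the coefficient of each monomial in a simple $(q,t)$-character is a sum of polynomials of the form $t^{k}+t^{k-2}+\cdots+t^{-k}$. \qed
\end{Cor}

\subsection{Components and crystals}

From now on $\Gamma=\{0\}$, and $\lambda$ is a dominant weight of $\fg$. The irreducible components of the $\fL(\mu,\lambda)$, for all weights $\mu$ of $\tg$, form the crystal $\tB(\lambda)$ of the irreducible $\tg$-module of highest weight $\lambda$ \cite{KS97,Sai02}. The operators at a vertex $k$ are defined by the fibration of Proposition~\ref{prop.fibration}(1) for the subdiagram $\{k\}$. If $k\in K$, this fibration takes place inside the fibers of the one for $K$. Hence a component corresponds to a pair $(Z',Z'')$, where $Z'$ is the highest element of its connected $K$-subcrystal, and $Z''$ is a component of $\fL_K$ giving its position in that subcrystal.

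\begin{Def}
A component of $\fL(\mu,\lambda)$ is \textit{admissible} if $\mu$ is white and the component has a dense open subset, contained in $\fM^\circ$, on which $\ck$ is trivial. Let $\cb(\lambda)\subseteq\tB(\lambda)$ be the set of admissible components.
\end{Def}

The number of admissible components of weight $\mu$ is the dimension of the top cohomology group $H_c^{D(\mu,\lambda)}(\fL^\circ(\mu,\lambda),\ck)$.

\begin{example}
Let $\tg=E_6$ and let $\lambda$ be its highest root. The variety of weight zero is the minimal resolution of the Kleinian singularity, and $\fM^\circ$ is the complement of the four black exceptional curves. The central curve meets two of these, and $\ck$ has monodromy of order $3$ at both points. The other white curve meets none, so it is the only admissible component. The remaining white weights are the six roots orthogonal to the black simple roots, and each gives a point. We obtain the seven-dimensional representation of $G_2$. For $E_7$, the same count gives $2+24=26$.
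\end{example}

Consider the diagram $K_i$ with framing $n\omega_i$. Its central fibers are the varieties of submodules of $R_i^{\oplus n}$. For $0\leq k\leq n$, the graphs of homomorphisms $R_i^{\oplus k}\to R_i^{\oplus(n-k)}$ form an open subset of one of these varieties. Let $Z_{n,k}$ be its closure. Write $+$ and $-$ for the highest and lowest elements of the $K_i$-crystal of highest weight $\omega_i$. We use Kashiwara's convention for tensor products.

\begin{Lem}\label{lem.strings}
The admissible components for $K_i$ and $n\omega_i$ are $Z_{n,0},\ldots,Z_{n,n}$. In the $n$-th tensor power of the crystal of $\omega_i$, the component $Z_{n,k}$ corresponds to $(-)^{\otimes k}\otimes(+)^{\otimes(n-k)}$.
\end{Lem}

\begin{proof}
The graphs form an affine space contained in $\fM^\circ$, so $Z_{n,k}$ is admissible. The element $(Y_{i,0}+Y_{i,0}A_{i,r_i}^{-1})^{*n}$ has $n+1$ monomials, of distinct weights, and their coefficients are Gaussian binomial coefficients. These have leading coefficient $1$. By Corollary~\ref{cor.betti}, there are at most $n+1$ admissible components.

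The component $Z_{k,k}$ is the lowest element $(-)^{\otimes k}$ of its crystal. The raising operators depend only on the generic module of a component. So a sequence of raising operators which takes $Z_{k,k}$ to the highest element does the same for $Z_{n,k}$. By the tensor product rule, it also takes $(-)^{\otimes k}\otimes(+)^{\otimes(n-k)}$ to the highest element. The second assertion follows.
\end{proof}

In any $\tg$-crystal, consider a connected $(J\cup\{i\})$-subcrystal whose highest weight restricts to $n\omega_i$. We call the sequence of its elements corresponding to $Z_{n,0},\ldots,Z_{n,n}$ an \textit{$i$-string}. Consecutive weights in an $i$-string differ by $\beta_i$.

\begin{Thm}\label{thm.crystal}
For each $i\in I$, the set $\cb(\lambda)$ is a disjoint union of $i$-strings. With the operators defined by these strings, $\cb(\lambda)$ is isomorphic to the crystal of the irreducible $\fg$-module $V(\lambda)$.
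\end{Thm}

\begin{proof}
Take $K=J\cup\{i\}$. By Proposition~\ref{prop.fibration}(3), a component $(Z',Z'')$ is not admissible unless $Z'$ has white weight. In that case, part (2) shows that it is admissible if and only if $Z'$ and $Z''$ are. So the first assertion follows from Lemma~\ref{lem.strings}.

The weight of the element $Z_{n,k}$ of an $i$-string has coefficient $n-2k$ on $\omega_i$. Hence the strings make $\cb(\lambda)$ a normal $\fg$-crystal, in the sense that $\varepsilon_i$ and $\varphi_i$ are the distances to the ends of the string. An element at the top of all its strings is killed by all raising operators of $\tg$, so it is the highest element $b_\lambda$ of $\tB(\lambda)$. Thus $\cb(\lambda)$ is a highest weight crystal.

We now argue as in \cite{BG01}. Joseph's theorem \cite[6.4.21]{Jos95} states that a family of normal highest weight crystals $\cb(\lambda)$, indexed by the dominant weights, is the family of crystals of the $V(\lambda)$ provided that $b_\lambda\otimes b_{\lambda'}$ always generates a subcrystal isomorphic to $\cb(\lambda+\lambda')$.

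To check this condition, consider a tensor product of letters $+$ and $-$ for $K_i$. The element $(+)\otimes(-)$ is highest of weight zero, so it forms a trivial crystal. Deleting such adjacent pairs therefore induces an isomorphism of connected crystals, and reduces the word to one of the form $(-)^{\otimes k}\otimes(+)^{\otimes l}$. By Lemma~\ref{lem.strings}, the original word lies in an $i$-string, and its successor is obtained by changing the leftmost undeleted $+$ to $-$. This is the tensor product rule for $\mathfrak{sl}_2$.

It follows that $\cb(\lambda)\otimes\cb(\lambda')$ is a union of $i$-strings of $\tB(\lambda)\otimes\tB(\lambda')$, and that these strings define the tensor product of $\fg$-crystals. The embedding $\tB(\lambda+\lambda')\to\tB(\lambda)\otimes\tB(\lambda')$ takes $i$-strings to $i$-strings. So it identifies $\cb(\lambda+\lambda')$ with the $\fg$-subcrystal generated by $b_\lambda\otimes b_{\lambda'}$.
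\end{proof}

\begin{Cor}\label{cor.tensor}
For dominant weights $\lambda,\lambda',\nu$ of $\fg$, the multiplicity of $V(\nu)$ in $V(\lambda)\otimes V(\lambda')$ is at most the corresponding multiplicity for $\tg$.
\end{Cor}

\begin{proof}
A highest element of the $\fg$-crystal $\cb(\lambda)\otimes\cb(\lambda')$ is a highest element of $\tB(\lambda)\otimes\tB(\lambda')$.
\end{proof}

\subsection{The generalized Springer correspondence}

We can now decompose the Lusztig sheaves on the ungraded varieties.

\begin{Thm}\label{thm.springer}
Let $W$ be any framing and let $\mu$ be a weight of $\fg$. Then
\[
\A_\mu\cong\bigoplus_\lambda\IC(\co_\lambda,\ck)\otimes V(\lambda)_\mu,
\]
where $\lambda$ runs over the dominant weights of $\fg$ with $\co_\lambda\neq\emptyset$.
\end{Thm}

\begin{proof}
A nonempty fiber of $\pi$ over a stratum $\co_\lambda$ has dimension $D(\mu,\lambda)/2$. By \eqref{e.additive}, $\pi$ is semismall, so $\A_\mu$ is perverse. By Lemma~\ref{lem.summands}, it is a direct sum of the sheaves $\IC(\co_\lambda,\ck)$ with $\lambda$ white. The multiplicity of such a sheaf is the rank of $\ch^{-\dim\co_\lambda}(\A_\mu)$ on $\co_\lambda$, which is
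\[
\dim H_c^{D(\mu,\lambda)}(\fL^\circ(\mu,\lambda),\ck).
\]
This is the number of elements of weight $\mu$ in $\cb(\lambda)$, and it equals $\dim V(\lambda)_\mu$ by Theorem~\ref{thm.crystal}.
\end{proof}

In Example~\ref{ex.springer}, the multiplicity spaces are the zero weight spaces of the $\mathfrak{sl}_{n/d}$-modules indexed by partitions of $n/d$. These are the irreducible representations of $S_{n/d}$, in agreement with Lusztig's generalized Springer correspondence \cite{Lus84}.


\end{document}
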